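\documentclass[11pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\ZZ}{\mathcal{Z}}
\title{Polynomial partitions of higher order\\ and the space--time trade-off for semialgebraic range searching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Semialgebraic range searching is well understood for linear storage and for logarithmic query time. Between these extremes, the known data structures for arbitrary point sets interpolate, and their storage exponent grows with the degree of the ranges.

We determine the optimal storage exponent in $\R^3$ for every query time $n^q$ with $0<q\le 2/5$. For example, query time $n^{2/5+\eps}$ can be achieved with storage $n^{12/5+\eps}$, for arbitrary real points and ranges of any constant complexity. The exponent $12/5$ is optimal already for quadrics, where the previous exponent was $21/5$. In every dimension $d\ge3$ we show that the optimal exponent is $(1+o(1))\frac1{d!}(\frac{d-1}q)^{d-1}$ as $q\to0$. The lower bounds hold in the semigroup and pointer machine models. The upper bounds come from a partition theorem in which cells are counted by Taylor coefficients.
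\end{abstract}

\section{Introduction}

\heading{Polynomial partitions.} The theorem of Guth and Katz \cite{GK} splits an $n$-point set in $\R^d$ into about $N^d$ parts of size $n/N^d$, so that a hypersurface of bounded degree crosses only about $N^{d-1}$ parts. The points on the zero set of the partitioning polynomial can be handled by the multilevel partitions of Matou\v{s}ek and Pat\'akov\'a \cite{MP}; also see Tidor and Yu \cite{TY}.

For points spread uniformly in a cube, the parts can be boxes of side $1/N$, and here one can do more. Over a box of side $1/N$ in $\R^{d-1}$, a smooth function is within $O(N^{-k})$ of its Taylor polynomial of degree $k-1$. For this accuracy, the coefficient of $x^\alpha$ is needed only up to $N^{|\alpha|-k}$. So we get a single family of
\[
N^{d-1+\sum_{|\alpha|<k}(k-|\alpha|)}=N^{d-1+\binom{k+d-1}{d}}
\]
curved plates, with $n/N^{d-1+k}$ points each, such that every smooth graph is covered by $N^{d-1}$ of them. The case $k=1$ corresponds to an ordinary partition.

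\heading{Partitions of higher order.} We prove an analogue for arbitrary point sets. The \emph{cells} in the following statement are semialgebraic sets whose complexity depends on $d$, $\eps$, and a prescribed degree, but not on $N$. They are defined in Section~\ref{s:prelim}, together with general position.

\begin{theorem}\label{t:part}
Let $d\ge3$ and $k\ge1$ be integers, and let $\lambda=d-1+k$. There are numbers $g$ and $\Phi$, with
\[
\begin{array}{lll}
g=2, & \Phi=\binom{k+2}3 & \text{if $d=3$ and $k\ge3$},\\[1mm]
g=d-1+o(1), & \Phi=(1+o(1))\,k^d/d! & \text{for $d$ fixed and $k\to\infty$},
\end{array}
\]
such that the following holds for every $\eps>0$ and all sufficiently large $N$. For every set $P\subset(0,1)^d$ of $n\ge N^{\lambda+1}$ points in general position, there is a family $\ZZ$ of at most $N^{g+\Phi+\eps}$ cells such that:
\begin{enumerate}
\item[\rm(i)] Every cell of $\ZZ$ contains at most $n/N^{\lambda-\eps}$ points of $P$.
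\item[\rm(ii)] If a cell $W$ contains at most $n/N^{\lambda+1}$ points of $P$, then $P\cap W$ can be partitioned by at most $N^{g+\eps}$ cells $V\subseteq W$, each contained in a cell of $\ZZ$.
\end{enumerate}
\end{theorem}

\heading{Range searching with semialgebraic sets.} Let $\Gamma_{d,D,s}$ consist of the subsets of $\R^d$ defined by at most $s$ polynomial inequalities of degree at most $D$. We want to store $n$ points, with weights in a commutative semigroup, so that the total weight in a query range from $\Gamma_{d,D,s}$ can be found quickly. We use the real RAM model. Put
\[
\sigma_d(q)=q+\sum_{\alpha\in\mathbb{Z}_{\ge0}^{d-1}}\max\Bigl\{0,\;1-q-\frac{|\alpha|q}{d-1}\Bigr\}.
\]
Thus $\sigma_3(\frac25)=\frac{12}5$, $\sigma_3(\frac13)=\frac{11}3$, and $\sigma_d(q)\sim\frac1{d!}(\frac{d-1}q)^{d-1}$ as $q\to0$.

\begin{theorem}\label{t:upper}
For all constants $D$, $s$, and $\eps>0$, range searching with $\Gamma_{d,D,s}$ on an arbitrary $n$-point set can be solved with polynomial preprocessing time, $O(n^{q+\eps})$ query time, and $O(n^{\sigma+\eps})$ storage, where
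\begin{enumerate}
\item[\rm(i)] $\sigma=\sigma_3(q)$ for $d=3$ and $0<q\le2/5$;
\item[\rm(ii)] $\sigma=(1+o(1))\sigma_d(q)$ for $d\ge3$ fixed and $q\to0$, with $\sigma$ independent of $D$ and $s$.
\end{enumerate}
The points in the range can be reported in additional time proportional to their number.
\end{theorem}

\begin{theorem}\label{t:lower}
Let $0<q<1-1/d$ and $D\ge(d-1)/q-d$. A data structure for $\Gamma_{d,D,2}$ with query time $O(n^q)$ needs storage $n^{\sigma_d(q)-o(1)}$ in the semigroup model. The same holds for reporting on a pointer machine in time $O(n^q+\text{output size})$.
\end{theorem}

We do not determine the exact exponent for $d=3$ and $2/5<q<2/3$, nor for $d\ge4$; see Section~\ref{s:remark}.

\heading{Related work.} Linear storage and query time $O(n^{1-1/d}\log^{O(1)}n)$ were achieved by Agarwal, Matou\v{s}ek, and Sharir \cite{AMS}, and more simply in \cite{MP}. Agarwal, Aronov, Ezra, and Zahl \cite{AAEZ} obtained logarithmic query time with storage $n^{m+\eps}$, where $m=\binom{D+d}d-1$ is the number of parameters of an inequality. Combining the two gives the storage exponent $m-(m-1)qd/(d-1)$; see \cite[Appendix]{AAEKS}. For $d=3$ and $q=2/5$, this is $4.2$ for quadrics and $8.2$ for cubics, while Theorem~\ref{t:upper} gives $2.4$ for all degrees.

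Afshani and Cheng \cite{AC1,AC2} showed that the exponent $m$ is necessary for query time $n^{o(1)}$. They also improved the trade-off for uniformly random points in the plane, matching their lower bounds for polynomial slabs and annuli, and they left open whether worst-case inputs behave in the same way. In the plane, cutting curves into pseudo-segments \cite{SZ} gives improvements for range stabbing \cite{CCZ} and for off-line queries \cite{AES}.

Several ideas in our proof come from other areas. The counting of pairs in Lemma~\ref{l:first} is modeled on Kaufman's projection argument \cite{Kau}. The use of Taylor expansions in Lemma~\ref{l:higher} follows the determinant method of Bombieri and Pila \cite{BP}. Working at a typical scale is in the spirit of local entropy averages \cite{HS}. The bookkeeping is done with Hrushovski's coarse dimension \cite{Hru}, as in Bays and Breuillard \cite{BB}. Theorem~\ref{t:lower} uses the methods of \cite{Cha89,CR,AC1}.

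\section{Preliminaries}\label{s:prelim}

We assume that $1/\eps$ is a large integer. We write $\pi_e$ for the projection to the first $e$ coordinates.

\heading{Cells.} We fix degrees $\Delta_d\le\dots\le\Delta_1$. Here $\Delta_d$ is prescribed, and $\Delta_e$ is sufficiently large in terms of $\Delta_{e+1}$ and $\eps$. A polynomial is \emph{admissible} if, for some $e$, it involves only $x_1,\ldots,x_e$ and has degree at most $\Delta_e$. The set $P$ is in \emph{general position} if its first coordinates are distinct and no nonzero admissible polynomial vanishes at $\binom{\Delta_1+d}d$ of its points.

The only cell in $\R^0$ is $\R^0$. A \emph{cell} in $\R^{e+1}$ is a subset of $(0,1)^{e+1}$ of the form $\{x\in C,\ y=f(x)\}$ or $\{x\in C,\ f^-(x)<y<f^+(x)\}$, where $C$ is a cell in $\R^e$ and $f^-<f^+$ on $C$. Each \emph{wall} $f,f^-,f^+$ is the $j$th real root of $Q(x,\cdot)$, for some $j$ and some polynomial $Q$ of degree at most $\Delta_{e+1}$. We do not require continuity.

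\begin{lemma}\label{l:cells}
\begin{enumerate}
\item[\rm(i)] A cell is defined by sign conditions on $O(1)$ admissible polynomials. For any $m$ admissible polynomials, $(0,1)^d$ can be partitioned into $O(m^{c})$ cells on which their signs are constant, where $c=c(d)$.
\item[\rm(ii)] The order of two walls in $\R^{e+1}$ over $x\in\R^e$ is determined by the signs at $x$ of $O(1)$ \emph{order polynomials}, whose degree is bounded in terms of $\Delta_{e+1}$.
\item[\rm(iii)] For a finite $P'\subset\R^d$ and $r\ge1$, there are $O(r^{c_1})$ pairs $(A^-,A^+)$ of sets, each defined by $O(1)$ admissible polynomials, with $|P'\cap A^+\setminus A^-|\le|P'|/r$, such that every cell $Z$ satisfies $A^-\subseteq Z\subseteq A^+$ for some pair. Here $c_1=c_1(d,\Delta_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are the standard facts behind cylindrical decomposition, namely, subresultants and Thom's lemma \cite{BPR}. For (iii), regard the points of $P'$ as hyperplanes in each space of coefficients, and take a $(1/Cr)$-cutting of a cube around the origin into relatively open simplices \cite{Cha93}. Locate each polynomial defining $Z$, suitably scaled, in a simplex. Its sign at a point is then decided, unless two vertices of the simplex have opposite signs there. Let $A^-$ consist of the points where all signs are decided and imply membership in $Z$, and add the undecided points to get $A^+$.
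\end{proof}

\heading{Trees.} A \emph{tree} in $\R^e$ of degree $b$ and height $h$ has root $\R^e$. Each node of depth less than $h$ carries a nonzero polynomial $Q$ of degree at most $b$, and its children are its intersections with the components of $\{Q\ne0\}$. The $O(1)$ points of $\pi_eP$ in the node with $Q=0$ become one-point leaves.

For $e\ge2$ we use a degree $b_e$ that is large in terms of $\Delta_{e+1}$ and $\eps$, and small in terms of $\Delta_e$. For $e=1$ we use the degree $b_{d-1}$, and for $e=0$ the tree is trivial. So a leaf is defined by $O(h)$ admissible polynomials. We also regard leaves as cylinders in $\R^d$.

\begin{lemma}\label{l:trees}
For every $e$ and every large $r$ there is a height $h=O(\log r)$, the same for $e=1$ and $e=d-1$, such that:
\begin{enumerate}
\item[\rm(i)] For every $P'\subseteq P$, there is a tree with at most $\max(1,|P'|/r^e)$ points of $P'$ in each leaf.
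\item[\rm(ii)] For every finitely supported distribution on order polynomials, there is a tree such that a random polynomial has a nonconstant sign on any given leaf with probability at most $1/r$.
\item[\rm(iii)] The leaves of any $m$ trees divide $P$ into $O((mh)^er^{e+\eps})$ classes.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{GK}, a polynomial of degree $b$ can leave at most a fraction $(C/b)^e$ of given points in each component. By Guth's theorem \cite{Guth}, it can be chosen so that each component meets at most a fraction $C/b$ of given hypersurfaces, counted with multiplicities. Here $C\ge2$ depends only on $e$ and on the degree of the hypersurfaces. So for $e\ge2$ we take the least $h$ with $(b/C)^h\ge r$. For $e=1$ it suffices to cut the line at $O(r)\le b^h$ quantiles.

For (iii), a product of $e$ polynomials of degree $b$ has at most $C'b^e$ complementary components. Hence $e$ trees have at most $(C'b^e)^h=O(r^{e+\eps})$ nonempty intersections of nodes of depth $h$. So among all $m$ trees there are $O((mh)^er^{e+\eps})$ sets of at most $e$ nodes with a common point.

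The one-point leaves contribute $O(1)$ classes per node. For any other $x\in\pi_eP$, take the component of $x$ in the subset of a large ball given by $Q_v^2\ge c_v$, where $v$ runs over the inner nodes containing $x$. The constants $c_v>0$ are small and generic. This component lies in the same leaves as $x$. A fixed generic linear function attains its minimum there at a critical point on the intersection of at most $e$ bounding hypersurfaces. Each set of at most $e$ nodes yields $O(1)$ such points, and the point determines the leaves.
\end{proof}

\heading{Coarse dimension.} To avoid a long hierarchy of error terms, we work in a sufficiently saturated and homogeneous elementary extension of $(V_{\omega+\omega},\in)$, with names for the reals and with a well-ordering. ``Finite'' now means hyperfinite, unless we say ``standard''. The well-ordering makes all our choices, such as those in the lemmas above, definable.

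Let $N$ be an infinite number, which may be used in all definitions. For an element $v$ and a small set $B$ of parameters, let
\[
\delta(v/B)=\inf\{\operatorname{st}\log_N|U| : v\in U,\ U\text{ finite and definable from }B\}.
\]
One can think of $\delta(v/B)\log N$ as the number of bits needed to describe $v$ given $B$. We say that $v$ is \emph{known} from $B$ \emph{at cost} $c$ if $\delta(v/B)\le c$, and just \emph{known} if $c=0$. A vector is known \emph{within} $\rho$ if some vector at distance at most $\rho$ from it is known.

Finite values satisfy $\delta(uv/B)=\delta(u/B)+\delta(v/Bu)$; see \cite{Hru} or \cite[Section~2]{BB}. For $\delta(v/B)<\infty$ we put $\mathrm I(u;v\mid B)=\delta(v/B)-\delta(v/Bu)$, and we call $u$ and $v$ \emph{independent} over $B$ if this is $0$. These quantities obey the usual rules for entropy and mutual information. A \emph{copy} of $v$ over $B$ is an element of the same type over $B$. By saturation, there is a copy independent of any given small set over $B$. By Ramsey's theorem, there is also an indiscernible sequence of independent copies.

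\begin{lemma}\label{l:dense}
Let $\delta(v/B)<\infty$. Let $U$ be a nonempty finite set definable from $B$, and let $U_v\subseteq U$ be definable from $Bv$, with $|U_v|\ge N^{-c}|U|$.
\begin{enumerate}
\item[\rm(i)] Some $u\in U_v$ has $\mathrm I(u;v\mid B)\le c$.
\item[\rm(ii)] Some subset of $U$ of size at most $N^{c+o(1)}$, definable from $B$, meets $U_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, saturation gives a standard $c'>c$ and a $B$-definable family $(A_u)_{u\in U}$ with $|A_u|\le N^{\delta(v/B)-c'}$ and $v\in A_u$ for all $u\in U_v$. At most $N^{\delta(v/B)-c'+c}$ elements lie in $N^{-c}|U|$ of the sets $A_u$, and $v$ is one of them. This is a contradiction. For (ii), $U_v$ belongs to a $B$-definable family of $N^{O(1)}$ subsets of density at least $N^{-c}$, and a random sample meets all of them.
\end{proof}

\section{A key lemma: Describing a shrinking cell by Taylor coefficients}\label{s:key}

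We fix $0\le e<d$ and $k\ge1$. Let $M_j=\binom{j-1+e}e$ be the number of monomials of degree less than $j$ in $e$ variables, let $M_0=0$, and let
\[
\Phi_e(k)=M_1+\dots+M_k=\tbinom{k+e}{e+1}.
\]

A \emph{history} $F$ is a step function $t\mapsto Z_t$ on $[0,1]$, with at most $\log N$ steps, whose values are decreasing cells in $\R^d$. We write $F_t$ for its restriction to $[0,t]$, and $P_t=P\cap Z_t$. For a cell $Z$ and $x\in\R^e$, let $I(Z,x)$ be the closure of the fiber of $\pi_{e+1}Z$ over $x$. Let $\widehat Z=\{p\in\R^d:p_{e+1}\in I(Z,\pi_ep)\}$.

An \emph{instance} consists of $N$, $P$, a finite set $S$ of histories, a set $X\subseteq\pi_eP$, a history $F\in S$, and a point $x\in X\cap\pi_eZ_1$. It also has a \emph{base}, a tuple containing $P,S,X$, which may be used in all definitions and is suppressed in the notation.

For a \emph{scale} $a>0$ we apply Lemma~\ref{l:trees} with $r=N^a$. Let $T_t$ be the leaf containing $x$ in the tree for $P_t$ from part (i). Let $T$ be the leaf containing $x$ in the tree from part (ii), for the following distribution. Choose the $j$th rational $s\in[0,1]$, $j\le\log N$, with probability proportional to $2^{-j}$. Choose $F'\in S$ uniformly, and then $F''\in S$ uniformly subject to $F''_s=F'_s$. Finally, choose a random cell of each, and a random order polynomial for the walls of their projections to $\R^{e+1}$.

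Let $\eta,K>0$. Split $[0,1]$ into intervals of length $\eps a$. The scale $a$ is \emph{good} if we can choose standard reals $b_1<b_2<\dots\le1-Ka$, one in each of these intervals apart from a fraction $\eta$, together with an element $u$ and sets $L_i$ of cells occurring in $S$, so that for all $i$:
\begin{enumerate}
\item[(G1)] $\delta(u/T)<\eps a$, the set $L_i$ is definable from $F,T,u$, and $|L_i|\le N^{\eps a}$;
\item[(G2)] $\delta(L_1\cdots L_i/F_{b_i},T,u)<(\Phi_e(k)+\eps)a$;
\item[(G3)] $I(Z_1,x)$ is covered by the intervals $I(Z,x)$ of those $Z\in L_i$ for which
\[
|P_{b_i}\cap T\cap T_{b_i}\cap\widehat Z|\le2\max\bigl\{1,\ N^{-(e+k-2\eps)a}|P_{b_i}|,\ |P_{b_i}\cap\widehat Z_{b_i+Ka}|\bigr\}.
\]
\end{enumerate}
So at most times, at cost $\Phi_e(k)a$, we either gain the factor $N^{(e+k)a}$ predicted by the uniform example, or jump far ahead in the history.

\begin{lemma}[Key lemma]\label{l:key}
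Let $\eta,K_1>0$, and let a standard finite list of parameter sets $(e,k,K,\theta)$ be given, with $1/\theta$ a positive integer. There are $\gamma>0$ and a finitely supported distribution on $\{\eps,\eps^2,\ldots\}$ with the following property. For each parameter set and each instance with
\[
|S|,|X|\le N^{K_1},\qquad\delta(F/x)\ge\operatorname{st}\log_N|S|-\gamma,
\]
the scale $\theta a$ is good with probability at least $1-\eta$ over the choice of $a$.
\end{lemma}

We first reduce to $\gamma=0$. Pt\'ak's lemma \cite{Ptak} says the following. Let a hereditary family of finite subsets of $\mathbb N$ contain a set of measure at least $\eta$ for every finitely supported distribution. Then some infinite set has all of its finite subsets in the family.

Suppose that the key lemma fails. Apply Pt\'ak's lemma to the sets of scales that, for every $\gamma>0$, are simultaneously bad for some instance. Both the hypotheses and badness are conjunctions of first-order formulas. So saturation yields an instance with $\gamma=0$ and infinitely many bad scales. Hence we may assume
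\[
\delta(F/x)=\delta(F)=\operatorname{st}\log_N|S|<\infty,\qquad\delta(x)<\infty,
\]
and we have to prove that \emph{every sufficiently small scale $a$ is good}.

Here is the idea. Over $T$, most pairs of walls do not cross. So the next $a$ units of information about the height of a wall are the same over all of $T$. At a typical time, this forces $T$ to be metrically small in all directions that matter. Taylor's theorem then shows that the height over $M_j$ sample points determines $ja$ units of information about the height over a further point.

\heading{Bins.} Let $A\subset\R$ be finite. To each interval $I$ with endpoints in $A$ we can assign a \emph{bin}, which is a closed interval $Y\supseteq I$ with a marked point in $I$, so that every number lies in $O(1+\log|A|)$ bins. Indeed, number $A$ in increasing order. If the indices of the endpoints differ by an amount in $[2^j,2^{j+1})$, mark an index divisible by $2^j$ and go $2^{j+1}$ indices to both sides of it. A one-point interval is its own bin.

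A \emph{column} is a copy of $x$ over $F$. Let $f$ be the upper wall of $\pi_{e+1}Z_1$, and let $I_t(x)=I(Z_t,x)$, so that $f(x)\in I_t(x)$. Let $Y_t(x)$ be the bin of $I_t(x)$, where $A$ consists of the endpoints over $x$ of all cells occurring in $S$. For $s\le t$ put $\varphi(s,t)=\delta(Y_t(x)/F_s,x)$. We have:
\begin{enumerate}
\item[(B1)] $Y_t(x)$ is known from $x$ and any of its points. In particular, it is known from $x$ and any later bin.
\item[(B2)] $Y_t(x)$ is known from $x$ and any interval of length at most $|I_t(x)|$ containing $f(x)$. Indeed, an endpoint of this interval lies in $I_t(x)$.
\item[(B3)] If $\varphi(s,t)>0$, then $|Y_t(x)|\ll|I_s(x)|$, meaning that the ratio is infinitesimal. Indeed, for each standard $m$, the bin avoids the $m+1$ points dividing $I_s(x)$ into equal parts.
\end{enumerate}

By (B1), $\varphi(r,s)+\varphi(s,t)\le\varphi(r,t)$. Let $\varphi_0(s,t)$ be the infimum of $\sum\varphi(t_i,t_{i+1})$ over the partitions of $[s,t]$. This function is additive. Let $w(b)$ be the derivative of $\varphi_0(0,\cdot)$ at $b$, which exists almost everywhere.

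For a suitable partition of $[0,1]$, the sum of the differences $\varphi-\varphi_0$ over its intervals is at most a prescribed $\gamma_*^2$. On such an interval $[s^*,t^*]$, the functions $(\varphi-\varphi_0)(s^*,\cdot)$ and $(\varphi-\varphi_0)(\cdot,t^*)$ are monotone. So their derivatives are at most $\gamma_*$ in absolute value, outside a set of total measure $2\gamma_*$. We note that $\varphi(s,t)$ lies between $\varphi_0(s,t)$ and $\varphi(s^*,t)-\varphi(s^*,s)$.

From now on, asymptotic notation refers to a fixed $b$ and a standard $a\to0$. Since $\gamma_*$ is arbitrary, for almost all $b$ and all times $r\le s\le t$ in $b+O(a)$ we get
\begin{equation}\label{e:rate}
\varphi(s,t)=w(b)(t-s)+o(a),\qquad\delta(Y_t(x)/F_r,Y_s(x),x)=w(b)(t-s)+o(a).
\end{equation}
For a fixed $\gamma_*$ and for $b\in(s^*,t^*)$ outside the exceptional set, we also get
\begin{equation}\label{e:future}
\mathrm I(F_t;Y_{t^*}(x)\mid F_s,Y_t(x),x)=\varphi(s,t^*)-\varphi(s,t)-\varphi(t,t^*)\le\gamma_*(t-s)+o(a).
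\end{equation}

\begin{lemma}\label{l:first}
Let $s<t$, with $s$ rational.
\begin{enumerate}
\item[\rm(i)] If $p\in T\cap\widehat Z_t$ and $\mathrm I(p;F_t\mid F_s,x)<a$, then $Y_t(x)$ is known from $F_s,x,p$. Hence $\mathrm I(p;F_t\mid F_s,x)\ge\min(a,\varphi(s,t))$ for all $p\in T\cap\widehat Z_t$.
\item[\rm(ii)] If $x'\in T$ is a column, $(x,x')$ is independent of $F$, and $\varphi(s,t)<a$, then $Y_t(x)$ is known from $F_s,x,x',Y_t(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde F_t$ be an independent copy of $F_t$ over $F_s,x,p$. Then $\mathrm I(F_t;\tilde F_t\mid F_s,x)<a$. Extend the two to copies $F',F''$ of $F$ over $x$, each extension being independent of the remaining data. This gives
\[
\delta(F'F''/x)>\delta(F)+\delta(F/F_s)-a.
\]
Let $m$ be the number of histories in $S$ that begin with $F_s$. Since $\delta(F)=\operatorname{st}\log_N|S|$, we have $\operatorname{st}\log_Nm=\delta(F/F_s)$. Consider the pairs of histories with a common restriction to $[0,s]$ that is shared by at most $2m$ histories. By the choice of $T$, at most $N^{-a+o(1)}m|S|$ of them have an order polynomial with a nonconstant sign on $T$. So $(F',F'')$ is not such a pair.

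The fibers of the last cells of $F_t$ and $\tilde F_t$ meet over $\pi_ep$, and so they meet over $x$. One of them contains an endpoint of the other. By (B1), the bin of one is known from $x$ and the other history. By independence and equality of types, $Y_t(x)$ is known from $F_s,x,p$.

For (ii), let $p$ lie over $x'$ at the marked point of $Y_t(x')$, with the remaining coordinates $0$. Then $\mathrm I(p;F_t\mid F_s,x)\le\varphi(s,t)<a$, and (i) applies.
\end{proof}

By \eqref{e:rate}, near $b$ we may use (ii) for real $s$ as well, provided that $w(b)(t-s)/a$ is bounded by a constant less than $1$.

For $w(b)>0$ we put $\tau=a/w(b)$, and we let $t(b)$ be $b+(k-\eps)\tau$ rounded down to a multiple of $a^2$.

\begin{lemma}\label{l:higher}
Let $\zeta>0$ and $M=M_k$. For every sufficiently small $a$ there is a tuple $\bar x=(x_1,\ldots,x_M)$ of copies of $x$ over $F,T$, independent of $(F,x)$ over $T$, such that the following holds for all $b$ with $w(b)>0$ outside a set of measure $\zeta$. With $G_b=(Y_{t(b)}(x_l))_{l\le M}$,
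\[
\delta(G_b/F_b,\bar x)\le(\Phi_e(k)+\zeta)a,\qquad\delta(Y_{t(b)}(x)/F_b,\bar x,x,G_b)\le\zeta a.
\]
\end{lemma}

\begin{proof}
For $e=0$ this is \eqref{e:rate}, so let $e\ge1$. In Step~4 we will fix a tuple $\xi$, containing $x$, that does not depend on $a$. For each $a$, we take an indiscernible sequence $\xi_1,\xi_2,\ldots$ of independent copies of $\xi$ over $F,T$, with columns $x_1,x_2,\ldots$. It suffices to prove the bounds with $x_{M+1}$ in place of $x$.

Where $t(b)$ is constant, both quantities are differences of monotone functions of $b$. So they are measurable, and we may argue for each $b$ separately. We freely discard sets of $b$ of small measure. In particular, $w$ is bounded away from $0$ and $\infty$.

\heading{Step 1: A common unit of length.} Let $\K_F$ be the real closed field of numbers definable from $F$. The lengths $|I_t(x)|$ are algebraic over $\K_F(x)$. We use Abhyankar's inequality \cite{EP}: in an extension of valued fields of transcendence degree at most $e$, the rational rank of the value group and the transcendence degree of the residue field grow by at most $e$. Thus the nonzero lengths fall into countably many classes, modulo elements of $\K_F$ and standard bounded factors. Almost every $b$ is a point of outer density of the set $\DD$ of times in its class. We fix $\DD$, a countable dense subset $\DD_0$, and a time $t_\circ<b$ in $\DD_0$.

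For a column $x'$ let $\beta(x')=|I_{t_\circ}(x')|$ and $\rho_t(x')=|I_t(x')|/\beta(x')$, and write $\rho_t=\rho_t(x)$. For $t\in\DD$, the numbers $\rho_t(x')$ of all columns are within a bounded factor of one element of $\K_F$. So by (B3) and \eqref{e:rate}, for suitable $o(a)$ terms, all columns $x'$, and $t=b+O(a)$,
\begin{equation}\label{e:lengths}
\rho_{t+o(a)}\ll\rho_t(x')\le|Y_t(x')|/\beta(x')\ll\rho_{t-o(a)}.
\end{equation}

Call a number $c$ \emph{moderate} at $b$ if $|c|\le\rho_t/\rho_{t+o(a)}$ for all $t=b+O(a)$, with a suitable $o(a)$ term. Call it \emph{huge} if, for each standard $m$, we have $|c|\ge(\rho_{b-a}/\rho_{b+a})^m$ for all small $a$. \emph{A fixed $c$ is moderate or huge at almost every $b$.} Indeed, let $|c|>2$, and consider the open set of times near which $\rho$ varies by at most a standard power of $|c|$. On this set, $\operatorname{st}(\log(\rho_s/\rho_t)/\log|c|)$ is locally a finite monotone function of $t$, and $c$ is huge at its points of continuity. At the density points of the complement, $c$ is moderate.

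The moderate numbers form a convex ring. Both notions are preserved by taking copies over $F$, since we can test them with times in $\DD$. A moderate factor in a precision $\rho_t$ can be absorbed by shifting $t$ by $o(a)$, and by \eqref{e:rate} such a shift of a bin costs $o(a)$.

\heading{Step 2: Linearization.} Let $\nu$ be the number of coefficients of the polynomial defining $f$. Let $z_0,\ldots,z_\nu$ be independent copies of $x$ over $F$, and let $y=(f(z_l)/\beta(z_l))_{l=0}^\nu$. By counting parameters, $Q(y)=0$ for a nonzero polynomial $Q$ of standard degree whose coefficients are algebraic over the $z_l$ and $\beta(z_l)$.

Let $q_m=\max_{|\alpha|=m}|\partial^\alpha Q(y)|$. The least $m$ maximizing $q_m\rho_t^m$ is positive and monotone in $t$. So for almost every $b$ it has the same value $m$ at two times $t_-<b<t_+$ in $\DD_0$, with $t_->t_\circ$. Call $b$ \emph{linear} if
\[
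\rho_{t'}^2\le\rho_{t_-}\rho_{t''}\quad\text{for some $t',t''\in\DD_0$ with }t_-<t'<b<t''<t_+.
\]
In this case $\rho_{t'}\ll\rho_{t_-}$ by (B3). Choose $Q^*=\partial^\alpha Q/q_m$, with $|\alpha|=m-1$, having a first derivative of absolute value $1$ at $y$. Then $|Q^*(y)|\le\rho_{t_+}$, and the derivatives of order $j\ge1$ at $y$ are at most $\rho_{t_-}^{1-j}$. Define $y^0$ like $y$, using the upper wall at time $t'$ instead of $f$. We have $|y-y^0|=O(\rho_{t'})$, and so
\[
Q^*(y^0)+\langle\nabla Q^*(y^0),y-y^0\rangle=O(\rho_{t_+}+\rho_{t'}^2/\rho_{t_-})=O(\rho_{t''}),
\]
where the gradient has norm of order $1$. We solve for the coordinate with the largest coefficient. By an automorphism over $F$, we may assume that its column is $x$. We obtain
\begin{equation}\label{e:linear}
f(x)/\beta(x)=c_x+\langle\ell,v\rangle+O(\rho_{t''}),\qquad|\ell|=O(1).
\end{equation}
Here $v$ consists of the remaining $\nu$ coordinates of $y$. We add the corresponding columns to the base, for each of the $\nu+1$ possible choices. They can be taken jointly independent of $(F,x)$, so this affects neither $\varphi$ nor the claim of the lemma.

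Now $v$ is known from $F_t$ within $O(\rho_t)$ for $t\in\DD$, $t\ge t'$. The number $c_x$ is definable from $F_{t'},x$. The vector $\ell$ is algebraic over $\K_0(x)$, for a countable real closed field $\K_0$ of numbers definable from $F_{t'}$. If $1/|\ell|$ is huge at $b$, we shrink $[t',t'']$ and absorb $\langle\ell,v\rangle$ into the other two terms. So we may assume that $\ell=0$ or that $1/|\ell|$ is moderate.

\heading{Step 3: Times that are not linear.} Let $\EE$ be the set of such $b$, for fixed $\DD,t_\circ,t_-,t_+$. The function $\log(\rho_{t_-}/\rho_t)$ at least doubles across each point of $\EE$. So it grows by an infinite factor across every interval that meets $\EE$ in positive measure. We claim that the measure of
\[
\EE_a=\{b\in\EE:\delta(Y_{t(b)}(x_2)/F_b,Y_{t^*}(x_1),x_1,x_2)>0\}
\]
tends to $0$. Given the claim, \eqref{e:future} shows that for $b\in\EE\setminus\EE_a$, each $Y_{t(b)}(x_l)$ is known from $F_b$, the columns, and $Y_{t(b)}(x_1)$ at cost $O(\gamma_*a)$. This gives both bounds of the lemma, since $k\le\Phi_e(k)$.

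Suppose that the claim fails. By Egorov's theorem, we may assume that \eqref{e:rate}, \eqref{e:lengths}, and the convergence of the density of $\EE$ to $1$ are uniform in $b$. Fix a large standard $m$. There are arbitrarily small scales $a_1,\ldots,a_m$, with $a_{i+1}\le a_i/(10k+10)$, whose sets $\EE_{a_i}$ have an intersection of measure bounded below independently of the scales. We choose $m$ points in this intersection, with mutual distances much larger than $a_1$. We realize the pairs $(x_1,x_2)$ for these scales as $(x,x^{(i)})$, with the $x^{(i)}$ independent over $F,x$.

Let $b$ be one of the $m$ points, and let $\tau_i=a_i/w(b)$. Take an independent copy $F'$ of $F$ over $F_b$, these columns, the bins $Y_t(x)$ for $t\le t^*$, and the bins $Y_{b+\tau_i/2}(x^{(i)})$. All these bins are known from $F_b$, the columns, and $Y_{t^*}(x)$, by Lemma~\ref{l:first}(ii). Since the bins over $x$ are shared, the lengths for $F'$ satisfy \eqref{e:lengths} with the numbers $\rho_t$ of $F$. Let $f'$ be the wall of $F'$ corresponding to $f$, and let $h_{b,i}=|f-f'|(x^{(i)})/\beta(x^{(i)})$. Then
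\[
\rho_{b+(k+1)\tau_i}\le h_{b,i}\le\rho_{b+\tau_i/3}.
\]
The upper bound comes from the shared bin over $x^{(i)}$. If the lower bound failed, then by (B2) the bin in the definition of $\EE_{a_i}$ would be known from $F'$ and $x^{(i)}$. By independence, this contradicts $b\in\EE_{a_i}$.

The $m^2$ time intervals in the last display are separated by portions of $\EE$ of positive measure. So the numbers $\log(\rho_{t_-}/h_{b,i})$ are infinite, and of any two, one is infinitely larger than the other. Therefore the $m^2$ numbers $h_{b,i}/\rho_{t_-}$ are algebraically independent over $\mathbb Q$. But they are algebraic over $O(m)$ numbers, namely, the coordinates of the columns and the coefficients of the walls. This is a contradiction.

\heading{Step 4: The functionals determined by one column.} It remains to treat linear $b$. We may assume that only a standard finite number of relations \eqref{e:linear} occur, and we consider one of them. Put $\kappa=\eps/k$ and $C_0=10k/\kappa$. We choose standard positive numbers $\gamma_\nu,\ldots,\gamma_0,\gamma_*$, each sufficiently small in terms of the previous ones. The implicit constants below do not depend on them.

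Let $J=[s_0,s_1]$ and $J^+=s_1+C_0|J|$, with $t'<s_0$ and $J^+<t''$. We say that $J$ \emph{carries} a linear subspace $E\ni\ell$ if there is a tuple $\xi^J$ containing $x$ and $E$ such that:
\begin{itemize}
\item $\xi^J$ has finite dimension $\delta$ and is independent of $F$, both over $F_{t'}$;
\item the orthogonal projection $\Pi_Ev$ is known within $\rho_{s_1}$ from $F_{s_0},\xi^J,Y_{J^+}(x)$, at cost $\gamma_{\dim E}|J|$.
\end{itemize}
By \eqref{e:linear}, short intervals $[b,b+a]$ carry the span of $\ell$. Let the \emph{rank} of $b$ be the largest $r$ such that arbitrarily short intervals $J$, with $\operatorname{dist}(b,J)<C_0|J|$, carry subspaces of dimension $r$.

By Vitali's theorem, applied to the sets $J\cup\{b\}$, we can cover all but a small measure of the points of rank $r$ by a standard finite number of disjoint intervals carrying subspaces of dimension $r$. We take them so short that $[s_0,J^+]$ lies in one interval $[s^*,t^*]$. The tuple $\xi$ promised above is the concatenation of $x$ and all these $\xi^J$.

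Let $b\in J$ have rank $r=\dim E$. Let $\omega_t=\min_{s\le t}|Y_s(x)|/\beta(x)$, which is known from $F_{t'},x,Y_t(x)$. The function
\[
\Theta(t)=\delta\bigl(\lfloor\Pi_Ev/\omega_t\rfloor\big/F_{s_0},\xi^J,Y_{J^+}(x)\bigr)
\]
is nondecreasing on $J$ and at most $\gamma_r|J|$. So we may assume $\Theta'(b)=O(\gamma_r)$. By \eqref{e:lengths}, the rounded vector for time $t$ is known from $F_{t+o(a)}$ and $\xi^J$. Hence, for $s\le t$ in $b+O(a)$, it is known from $F_s,\xi^J,Y_{J^+}(x)$ at cost $\Theta(t)-\Theta(s-o(a))$. By \eqref{e:future} and \eqref{e:rate}, we can replace $Y_{J^+}(x)$ by $Y_t(x)$ at an extra cost $O(\gamma_*a)$. After shifting $t$ by $o(a)$, we get:
\begin{equation}\label{e:E}
\text{$\Pi_Ev$ is known within $\rho_t$ from $F_s,\xi^J,Y_t(x)$, at cost $O(\gamma_ra)$.}
\end{equation}
The same holds for the copies $\xi^J_l$, with subspaces $E_l$ and projections $\Pi_l$. These copies are jointly independent of $F$ over $F_{t'}$.

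Choose times $t_j=b+j(1-\kappa)\tau+o(a)$ in $\DD$, $j=0,\ldots,k$, with $t_0\le b$. Let $R=\max_j\rho_{t_j}/\rho_{t_{j+1}}$. We claim that for small $a$,
\begin{equation}\label{e:close}
\|\Pi_l-\Pi_{l'}\|\le1/R.
\end{equation}
Otherwise some unit vector of $E_{l'}$ has distance more than $1/R$ from $E_l$. Let $E^+$ be its span with $E_l$. Let $j$ attain the maximum defining $R$, and put $J'=[t_j-\kappa\tau/2,t_j]$ and $t=t_{j+1}+\kappa\tau/4$. Given the two columns and the history up to the beginning of $J'$, the bin $Y_t(x_{l'})$ is known from $Y_t(x_l)$, by Lemma~\ref{l:first}(ii). By \eqref{e:E} for both columns, $\Pi_{E^+}v$ is then known within $O(R\rho_t)\ll\rho_{t_j}$, at cost $O(\gamma_ra)\le\gamma_{r+1}|J'|$. So $J'$ carries a subspace of dimension $r+1$. For small $a$ this contradicts the definition of rank.

\heading{Step 5: Taylor expansion.} The copies of $\ell$ need not be close to each other. We replace $\ell$ by vectors that depend only on $E$.

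Let $\Lambda$ be the real closure of $\K_0(x,\Pi_E)$. It is countable, so we may assume that each of its elements is moderate or huge. Let $\K_1$ be a maximal subfield of moderate elements of $\K_0$, and let $\Lambda_1\supseteq\K_1$ be such a subfield of $\Lambda$. Both are real closed and map isomorphically onto the residue fields of the valuation rings of moderate elements. So $\ell$ and $\Pi_E$ differ from a vector $\ell^\circ$ and a projection $\Pi^\circ$ over $\Lambda_1$ by inverses of huge numbers, and $\Pi^\circ\ell^\circ=\ell^\circ$. These errors are smaller than every standard power of $1/R$. By Abhyankar's inequality, $\ell^\circ$ lies on a variety $\Sigma$ of dimension at most $e$ defined over $\K_1$.

The span of $\Sigma\cap\operatorname{im}\Pi^\circ$ has a basis consisting of points of this intersection that are algebraic over $\K_1(\Pi^\circ)$. The vector $\ell^\circ$ is a combination of them with coefficients in $\Lambda_1$. Let $\psi$ be one of these points, and let $\psi_l$ be its copy corresponding to $\xi_l$.

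By smooth cell decomposition over $\K_1$, the vector $\psi$ is the value at $\Pi^\circ$ of a $C^1$ semialgebraic map on a $C^1$ manifold. Also, $\psi$ lies on a $C^k$ semialgebraic manifold of dimension at most $e$. All of these are defined over $\K_1$. The radii and constants in the corresponding local Lipschitz and Taylor estimates can be chosen in $\Lambda_1$, so they and their inverses are moderate. The estimates are first-order statements, and they transfer to the copies.

Thus \eqref{e:close} implies that the $\psi_l$ are within a moderate multiple of $1/R$ of each other. Hence, for $1\le j\le k$, they are within a moderate multiple of $R^{-j}$ of a linear subspace of dimension at most $M_j$. This subspace is spanned by the derivatives of order less than $j$ of a parametrization at $\psi_1$.

So any $M_j+1$ of the $\psi_l$ have a linear combination, with largest coefficient $1$, whose norm is a moderate multiple of $R^{-j}$. The vector $v$ is known from $F_b$ within $O(\rho_{t_0})$, and $\rho_{t_0}R^{-j}\le\rho_{t_j}$. Therefore the same combination of the numbers $\langle\psi_l,v\rangle$ is known from $F_b$ and the $\xi^J_l$ within $\rho_{t_j-o(a)}$.

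We need a unit for rounding. We choose $\omega\in\K_F$ that exceeds this error, is still at most $\rho_{t_j-o(a)}$ for a larger $o(a)$ term, and is known from $F_b,x_l,Y_{t_j}(x_l)$ for every $l$. To obtain it, use \eqref{e:lengths} to find an interval in this range, with endpoints in $\K_F$, that contains $|Y_s(x_l)|/\beta(x_l)$ for some $s<t_j$ and all $l$. Its endpoints lie in a definable set of size $N^{O(1)}$, and we let $\omega$ be the marked point of its bin.

Let $y_l=\lfloor\langle\psi_l,v\rangle/\omega\rfloor$, and let $B$ consist of $F_b$, $\omega$, and all $\xi^J_l$. Among any $M_j+1$ of the $y_l$, one is known from the others and $B$. By indiscernibility and independence, the dimension over $B$ of a set of the $y_l$ depends only on its size. So it is the same for sizes $M_j$ and $M_j+1$. Hence \emph{every} $y_l$ with $l>M_j$ is known from $y_1,\ldots,y_{M_j}$ and $B$.

Now suppose that we are given $F_b$, the $\xi^J_l$, and the bins $Y_{t_j}(x_l)$ for $l\le M_j$. Then $\omega$ is known, and \eqref{e:E} gives $y_1,\ldots,y_{M_j}$ at cost $O(\gamma_\nu a)$. For $l>M_j$ we get $y_l$. Doing this for every basis vector $\psi$ and using \eqref{e:linear}, we locate $f(x_l)/\beta(x_l)$ in a known interval whose length is a moderate multiple of $\omega$. By (B2) and \eqref{e:rate}, we obtain $Y_{t_j}(x_l)$ at total cost $O(\gamma_\nu a)$.

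For $j=k$ this is the second bound of the lemma. For the first bound, we reveal the bins $Y_{t(b)}(x_l)$ one by one. If $M_j<l\le M_{j+1}$, then the $l$th bin costs at most $(k-j)a+O(\gamma_\nu a)$, by \eqref{e:rate}. Finally, $\sum_{j<k}(M_{j+1}-M_j)(k-j)=\Phi_e(k)$. By independence, replacing the $\xi^J_l$ by the $x_l$ does not change these costs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:key}]
Choose $\zeta$ much smaller than $\eps$ and $\eta$, and take $\bar x$ from Lemma~\ref{l:higher}. For $w(b)=0$, let $t(b)=b+Ka$ and let $G_b$ be empty. Then the bounds of that lemma follow from \eqref{e:rate}.

By the theorems of Lusin and Egorov, there is a compact set of measure at least $1-\zeta$, independent of $a$, on which $w$ is continuous, its positive values are bounded below, and \eqref{e:rate} is uniform. We choose the $b_i$ in this set, outside the exceptional set of Lemma~\ref{l:higher}.

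Let $b=b_i$ and $t=t(b)$. First we check that $Z_t$ satisfies the inequality in (G3), even without the factor $2$. This is clear for $w(b)=0$. For $w(b)>0$, we apply Lemma~\ref{l:first}(i) to $k$ disjoint rational subintervals of $[b,t]$ of length $(1-\eps/k)\tau+o(a)$. Adding up, we get $\mathrm I(p;F_t\mid F_b,x)\ge(k-\eps)a-o(a)$ for all $p\in T\cap\widehat Z_t$. By Lemma~\ref{l:dense}(i), $\widehat Z_t$ contains at most a fraction $N^{-(k-2\eps)a}$ of $P_b\cap T\cap T_b$. The latter set has at most $\max(1,N^{-ea}|P_b|)$ points.

Next, we construct $L_i$. Let $B=(F_b,T,\bar x,G_b)$. Let $U\ni F_t$ be a $B$-definable set of restrictions of members of $S$, with $\log_N|U|\le\delta(F_t/B)+\zeta a$. Let $U'$ consist of the members whose last cell has the bin $Y_t(x)$ over $x$, and whose count in (G3) is at most that of $Z_t$ rounded up to a power of $2$.

Let $U^+\subseteq U'$ consist of the members whose interval over $x$ reaches at least as high as $I_t(x)$. Then $F_t$ is among the top $|U^+|$ members of $U'$. Since $x$ and $F$ are independent over $B$,
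\[
\operatorname{st}\log_N|U^+|\ge\delta(F_t/B,x,Y_t(x))\ge\delta(F_t/B)-\zeta a.
\]
The same holds for the set $U^-$ of members reaching at least as low. By Lemma~\ref{l:dense}(ii), a $B$-definable set of size at most $N^{3\zeta a}$ meets both. Let $L_i$ consist of the last cells of its members. The two intervals so obtained contain the marked point of $Y_t(x)$, and so they cover $I_t(x)$. This proves (G3).

For $i'\le i$, we have $t(b_{i'})\le t(b_i)+o(a)$, by the continuity of $w$. If $w(b_i)=0$, then all earlier nonempty $G_{b_{i'}}$ are definable from $F_{b_i},\bar x$. So (B1), \eqref{e:rate}, and Lemma~\ref{l:higher} give (G2) with $\bar x$ in place of $u$.

It remains to make $u$ cheap. The properties just proved are witnessed by one formula in $\bar x,F,x$. Take a $T$-definable set containing $\bar x$ of size at most $N^{\delta(\bar x/T)+\zeta a}$. Since $\bar x$ is independent of $(F,x)$ over $T$, a fraction at least $N^{-2\zeta a}$ of this set satisfies the formula. Lemma~\ref{l:dense}(ii) provides $u$ with $\delta(u/T)\le2\zeta a$.
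\end{proof}

\section{Proof of Theorem~\ref{t:part}}\label{s:main}

The key lemma applies only at most times of a history. So we keep a whole history around each point, improve all of its cells at once, and bound their \emph{average} cost.

Let $\theta_e=1$ for $e\in\{0,1,d-1\}$, and let $\theta_e=1/\lfloor k^{1/d}\rfloor$ for $2\le e\le d-2$. We put
\[
k_e=\lambda/\theta_e-e,\qquad g=d-1+\sum_{e=2}^{d-2}e\theta_e,\qquad\Phi=\max_{0\le e<d}\theta_e\Phi_e(k_e).
\]
For $d=3$ we get $g=2$ and $\Phi=\max\{k+2,\binom{k+2}2,\binom{k+2}3\}$. In general, the term $e=d-1$ is $\binom{k+d-1}d$, and the others are $O(k^{d-2/d})$. So $g$ and $\Phi$ are as stated.

By transfer, it suffices to prove the theorem for infinite $N$. We fix $W$, and we allow $P$ in all definitions. In this section, histories are indexed by $[0,\eps]$ and have a standard number of steps, at standard times. The constants in $O(\eps)$ and $O(\eta)$ depend only on $d$ and $k$.

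\begin{lemma}\label{l:step}
There is a standard finite set of scales $a\le\eps$ with the following property. Let $H\ge N$ be definable, with $|P\cap W|\le H/N$. Let $F$ be a history, and let $V\subseteq W\cap Z_\eps$ be a cell. Suppose that $|P\cap Z_b|\le N^{-b}H$ for all $b$, and that the average of $\delta(F_b)$ over $b\in[0,\eps]$ is at most $g+\Phi+1$.

Then $P\cap V$ can be partitioned by cells $V'\subseteq V$, each with a scale $a$ and a history $F'$ whose cells $Z'_b$ contain $V'$. The whole family is definable from $F,V,W$, and:
\begin{enumerate}
\item[\rm(i)] at most $N^{(g+O(\eps))a}$ of the cells $V'$ have scale $a$;
\item[\rm(ii)] $|P\cap Z'_b|\le N^{-b-(\lambda-O(\eps))a}H$ for all $b$;
\item[\rm(iii)] the average of $\delta(F'_b/F_b)$ is at most $(g+\Phi+O(\eps))a$.
\end{enumerate}
\end{lemma}

The lemma implies the theorem. We start with $V=W$, with the constant history $(0,1)^d$, and with $H=N^\eps n$. We apply the lemma repeatedly, decreasing $H$ according to (ii), until the sum of the scales along a branch reaches $1$. This takes a bounded standard number of rounds. By saturation, in each round finitely many formulas serve all the triples $(F,V,W)$ that arise, so the construction remains definable.

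We obtain at most $N^{g+O(\eps)}$ cells $V$. Each of them lies in a cell $Z_b$ with $\delta(Z_b)\le g+\Phi+O(\eps)$ and $|P\cap Z_b|\le N^{-\lambda+O(\eps)}n$. By saturation again, for all $W$ together, these cells can be taken from a standard finite union of definable sets of size $N^{g+\Phi+O(\eps)}$. This gives $\ZZ$, and it remains to rescale $\eps$.

\begin{proof}[Proof of Lemma~\ref{l:step}]
We first construct $a$ and $F'$ for a fixed point $p\in P\cap V$. Two observations will be used repeatedly.

First, $m$ admissible polynomials have $O(m^d)$ sign patterns \cite{BPR}. So a standard number of choices, each determined by the signs at $p$ of a known list of $N^c$ admissible polynomials, costs at most $dc$ \emph{in total}.

Second, let $A\ni p$ be defined by $O(\log N)$ admissible polynomials. We can \emph{insert} a standard number of such sets into a history, at prescribed times. At each breakpoint, we apply Lemma~\ref{l:cells}(i) to the previous new cell, the current old cell, and the inserted sets, and we take the cell containing $p$. There are only $(\log N)^{O(1)}$ possibilities, so the new history up to time $b$ is known from the old one and the sets inserted so far.

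\heading{Parameters.} We choose $\eta$ sufficiently small in terms of $\eps$, $k$, and the constant $c_1$ of Lemma~\ref{l:cells}. Then we choose $K_0$ large, $K_1$ much larger, and $m_0=\lceil d/\eta\rceil$.

For $m=1,\ldots,m_0$ in turn, we choose $K^{(m)}\ge\lambda$ with $K^{(m)}\gamma^{(m')}>6m\lambda$ for all $m'<m$. We apply the key lemma to the parameter sets $(e,k_e,K^{(m)}/\theta_e,\theta_e)$, $0\le e<d$. This gives $\gamma^{(m)}\le1$ and a distribution $\mu_m$.

Finally, we choose powers $D_1<\dots<D_{m_0}\le\eta\eps$ of $\eps$. The \emph{scales of order $m$} are the numbers $D_m\alpha$ with $\alpha$ in the support of $\mu_m$. We make $K_1D_{m-1}$ much smaller than $\eps$ times each of them.

\heading{Blocks.} We define histories $F^1=F,F^2,\ldots,F^{m_0}$, with cells $Z^m_b$. Given $F^m$, we split $[0,\eps]$ into \emph{blocks of order $m$}, of length $D_m$. For a block $J$, let $B_J$ be the part of $F^m$ up to the beginning of $J$, and let $F_J$ be its restriction to $J$. The block is \emph{tame} if $\delta(F_J/B_J)\le K_0D_m$.

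For a tame block, we choose a $B_J$-definable set $S_J\ni F_J$ of histories with
\[
\log_N|S_J|\le\delta(F_J/B_J)+\gamma^{(m)}D_m/2.
\]
We regard this as the setting of Section~\ref{s:key}, with $J$ rescaled to $[0,1]$ and $N$ replaced by $N^{D_m}$. For each $e$, let $\QQ_{J,e}$ consist of the following admissible polynomials on $\R^e$:
\begin{itemize}
\item those defining the projections to $\R^e$ of the cells occurring in $S_J$;
\item the order polynomials for the walls of their projections to $\R^{e+1}$;
\item those defining the leaves of all trees of Section~\ref{s:key}, for all members of $S_J$ and all scales $\theta_e\alpha$ with $\alpha$ in the support of $\mu_m$.
\end{itemize}
The list is definable from $B_J$ and has size $N^{O(K_0D_m)}$. Let $X_{J,e}\subseteq\pi_eP$ contain one representative of each sign pattern, and let $x_{J,e}$ be the representative of $\pi_ep$. Call $J$ \emph{$e$-dependent} if
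\[
\mathrm I(x_{J,e};F_J\mid B_J)>\gamma^{(m)}D_m/2.
\]
No block is $0$-dependent. If a tame block is not $e$-dependent, then the key lemma applies to it with this $e$.

To obtain $F^{m+1}$, we insert at the beginning of each tame block $J$ the cell containing $p$ in the decomposition for $\bigcup_e\QQ_{J,e}$. By the two observations, $\delta(F^m_b/F_b)\le\eps a$ for every scale $a$ of order $m$. Since $\delta(F_b)$ is monotone, it is $O(1/\eta)$ for $b\le(1-\eta)\eps$. So for large $K_0$, only a fraction $O(\eta)$ of the blocks of each order are not tame.

\heading{Choosing the scale.} Let $U_{e,m}$ be the union of the $e$-dependent blocks of order $m$. By the pigeonhole principle, we can fix $m$ so that $U_{e,m}\setminus\bigcup_{m'<m}U_{e,m'}$ has measure at most $\eta\eps$ for every $e$.

For a tame block $J$ of order $m$, let $e(J)$ be the least $e\le d-2$ such that $J$ is $(e+1)$-dependent, and let $e(J)=d-1$ if there is none. Then $J$ is not $e(J)$-dependent. By the key lemma and averaging, we can fix a scale $a=D_m\alpha$ such that $\theta_{e(J)}\alpha$ is good for all but a fraction $\eta$ of the tame blocks. We write $K=K^{(m)}$.

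Split $[0,\eps]$ into \emph{slots} of length $\eps a$. A slot is \emph{served} if it lies in a block $J$ with a good scale and contains one of the times $b_i$ provided by goodness. For $e=e(J)<d-1$ we also require that $\bigcup_{m'<m}U_{e+1,m'}$ cover at least half of $[b_i,b_i+Ka]$. This interval lies in $U_{e+1,m}$, so by the choice of $m$ the requirement excludes a fraction $O(\eta)$ of the slots. We keep one $b_i$ per served slot, and we declare the first slot unserved. Altogether, a fraction $O(\eta)$ of the slots are unserved.

For the time $b=b_i$ of a served slot, we claim that
\begin{equation}\label{e:ahead}
|P\cap Z^m_b\cap\widehat Z^m_{b+Ka}|\le N^{-b-\lambda a}H+O(1),
\end{equation}
where the hat refers to $e=e(J)$. Closing the fibers adds $O(1)$ points, by general position. So for $e=d-1$ the claim follows from $K\ge\lambda$.

Let $e<d-1$. For some $m'<m$, the $(e+1)$-dependent blocks $J'$ of order $m'$ contained in $[b,b+Ka]$ have total length at least $Ka/(3m)$. Let $p'\in P$ have the same representatives $x_{J',e+1}$ as $p$. Each of them is definable from $p'$ and $B_{J'}$, and hence
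\[
\mathrm I(p';F^{m'}_{b+Ka}\mid F^{m'}_b)\ge\sum_{J'}\mathrm I(x_{J',e+1};F_{J'}\mid B_{J'})\ge\frac{\gamma^{(m')}Ka}{6m}>\lambda a.
\]
By Lemma~\ref{l:dense}(i), such points $p'$ form at most a fraction $N^{-\lambda a}$ of $P\cap Z^{m'}_b$. The polynomials of $\QQ_{J',e+1}$ have constant signs on $\pi_{e+1}Z^m_{b+Ka}$, and so \eqref{e:ahead} follows.

\heading{The new history.} To each slot we assign a set $A\ni p$.

For a served slot, note that $\pi_ep$ and $x_{J,e}$ have the same leaves and see the same order of walls. So by (G3) and \eqref{e:ahead}, some $Z\in L_i$ satisfies
\begin{equation}\label{e:A}
p\in A:=Z^m_{b_i}\cap T\cap T_{b_i}\cap\widehat Z,\qquad|P\cap A|\le N^{-b_i-(\lambda-3\eps)a}H.
\end{equation}
We make the choices canonical. In each block, $u$ belongs to a list of at most $N^{\eps a}$ elements definable from $B_J$ and $T$. We replace it by the first element of the list for which the formulas witnessing (G1) and (G2) hold and all served slots of the block have a solution of \eqref{e:A}. Then we take the first solution in each $L_i$. Given the leaves and $F^m$ up to the end of the block, these choices are determined by the signs at $p$ of $O(N^{2\eps a})$ polynomials.

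For an unserved slot beginning at $b$, we apply Lemma~\ref{l:cells}(iii) to $P\cap Z_b$ with $r=N^{\lambda a}$. We let $A=Z_b\cap A^+$, where $A^+$ belongs to the cell $Z_{b+\lambda a}$, or to $W$ if $b+\lambda a>\eps$. Then $|P\cap A|\le2N^{-b-\lambda a}H$.

We obtain $F'$ from $F^m$ by inserting each $A$ at the beginning of the next slot, if there is one. The set of the first slot is inserted at time $0$. This gives (ii).

For (iii), we add up the costs of $F'_b$ given $F_b$.
\begin{itemize}
\item The history $F^m_b$ costs at most $\eps a$.
\item The trees used up to time $b$ are definable from $F^m_b$, and their number is standard. We regard those with $e=1$ as trees in $\R^{d-1}$. By Lemma~\ref{l:trees}(iii), all their leaves together cost $(g+O(\eps))a$.
\item The served slots of all completed blocks together cost at most $2d\eps a$.
\item In the current block, $u$ costs $\eps a$, the lists $L_i$ with $b_i\le b$ cost $(\Phi+\eps)a$ by (G2), and the choices from these lists cost $d\eps a$.
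\item An unserved slot beginning at $b'\le b$ costs at most $c_1\lambda a$, and nothing if $b\ge b'+\lambda a$. On average over $b$, these slots cost $O(\eta)c_1a/\eps\le\eps a$.
\end{itemize}

\heading{The partition.} The construction for $p$ is a \emph{rule}, definable from $F,V,W$, with three rounds. The first round locates $p$ in the decompositions that define $F^m$. The second locates it in a standard number of trees. The third locates it in a decomposition for $O(N^{2\eps a})$ polynomials, and performs the insertions. The rule \emph{succeeds} for a point if the resulting history contains that point and satisfies the formulas witnessing (ii) and (iii).

By saturation, a standard finite number of rules suffices for all of $P\cap V$. We try their scales in increasing order, run all rules of one scale simultaneously, and stop at the first success. The rules of scale $a$ have at most $N^{(g+O(\eps))a}$ joint outcomes, by the first observation and Lemma~\ref{l:trees}(iii). The scales are powers of $\eps$, so the smaller ones contribute a factor $N^{O(\eps a)}$. The points with a given outcome are cut out by $O(\log N)$ admissible polynomials, and we split them into $(\log N)^{O(1)}$ cells $V'$. This proves (i).
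\end{proof}

\section{The range searching result}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $\Delta_d=D$, and let $N$ be a large constant. Suppose first that $P\subset(0,1)^d$ is in general position. A query range splits into $O(1)$ cells, so it suffices to answer queries with a cell $R$.

If $n<N^{\lambda+1}$, we store the list of points. Otherwise, we apply Lemma~\ref{l:cells}(iii) with $r=N^{\lambda+1}$. For each pair $(A^-,A^+)$, we store $P\cap A^-$ and its weight, and we split $A^+\setminus A^-$ into $O(1)$ cells $W$. We store the partitions of these cells given by Theorem~\ref{t:part}, and we build the structure recursively for $P\cap Z$, for each $Z\in\ZZ$.

Given $R$, we find its pair and take the weight of $P\cap A^-$. For each stored cell $V$ of that pair, we split $R\cap V$ into $O(1)$ cells and pass them to a child $Z\supseteq V$. Every point of $P\cap R$ is counted exactly once. The query time and the storage satisfy
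\[
Q(n)\le CN^{g+\eps}Q(n/N^{\lambda-\eps})+O_N(1),\qquad S(n)\le N^{g+\Phi+\eps}S(n/N^{\lambda-\eps})+O_N(n),
\]
where $C$ does not depend on $N$. Hence $Q(n)=O(n^{g/\lambda+O(\eps)})$ and $S(n)=O(n^{(g+\Phi)/\lambda+O(\eps)})$. The cells of a node have a constant number of coefficients in total. So they can be found in polynomial time by enumerating sign patterns \cite{BPR}.

For $d=3$ and $k\ge3$, the exponents are $q=2/(k+2)$ and $\sigma_3(q)$. The function $\sigma_3$ is linear between consecutive values of this form. An intermediate $q$ is obtained by using $k$ in the upper levels of the recursion and $k+1$ in the lower levels. For (ii), we take the least $k$ with $g/\lambda\le q$.

An arbitrary $P$ is scaled into the cube and perturbed symbolically, as in \cite{AMS}. We replace each inequality $h\ge0$ by $h+\eps_0>0$, and each point $p$ by $p+\eps_1v_p$. Here $0<\eps_1\ll\eps_0$ are infinitesimals and the $v_p$ are generic real vectors. The answers do not change. The new set is in general position, because the leading coefficient of each interpolation determinant is the determinant for the $v_p$. For fixed $n$ and $N$, Theorem~\ref{t:part} is a first-order statement, so it holds over every real closed field. Decomposing a cell creates only derivatives and polynomials in fewer variables. So every polynomial met by a query arises from $O(1)$ stored or query polynomials by $O(1)$ operations, and the symbolic arithmetic has a constant overhead.
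\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Let $e=d-1$, and write $q=e/(e+k)$ with a real $k>1$, and $n=N^{e+k}$. Let $M$ be the number of monomials $x^\alpha$ on $\R^e$ with $|\alpha|<k$, and let the sum of their degrees be $em$. Then $m\ge1$, and $n^{\sigma_d(q)}=N^{e+\Psi}$ with $\Psi=kM-em$.

Let $f$ be a combination of these monomials with uniformly random coefficients in $[0,1]$. The query is the slab $|y-f(x)|\le N^{\eps-k}$, which belongs to $\Gamma_{d,D,2}$. Let $P$ be a uniform random set in $[0,1]^e\times[-1,M+1]$. Apply Chernoff's bound and a union bound over a fine grid of coefficients. With high probability, every slab has $\Omega(N^{e+\eps})$ points. Moreover, the slabs of any $f_0,\ldots,f_M$ share at most $\max(c,N^{e+3\eps}\operatorname{vol}U)$ points. Here $c$ is a constant, and $U\subseteq[0,1]^e$ is the set where all $|f_i-f_0|\le8N^{\eps-k}$.

Let $A\subseteq P$ with $|A|>c$, and let $K_A$ be the set of $f$ whose slab contains $A$. We claim that
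\begin{equation}\label{e:vol}
|A|\operatorname{vol}K_A\le N^{-\Psi+O(\eps)}.
\end{equation}
Choose $f_0,\ldots,f_M\in K_A$ spanning a simplex of maximum volume. Then $\operatorname{vol}K_A=O(|\det(f_i-f_0)|)$ and $\operatorname{vol}U\ge|A|N^{-e-3\eps}$.

By Fubini's theorem and dyadic pigeonholing, there are $l_1,\ldots,l_e$ with product at least $N^{-o(1)}\operatorname{vol}U$, and a subset of $U$ in which $x_i$ ranges over a set of measure at least $l_i$ once $x_1,\ldots,x_{i-1}$ are fixed. Choose $\lceil k\rceil$ values of $x_1$ at mutual distances $\Omega(l_1)$. For each of them choose $\lceil k\rceil$ values of $x_2$ at mutual distances $\Omega(l_2)$, and so on. Keep the points whose index vector $\alpha$ satisfies $|\alpha|<k$. By Newton interpolation in one variable at a time, the matrix of the monomials at these points has determinant $\Omega((l_1\cdots l_e)^m)$. Its product with the coefficient matrix of the $f_i-f_0$ has entries $O(N^{\eps-k})$. This proves \eqref{e:vol}.

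In the semigroup model, a query covers its points by $O(N^e)$ stored subsets of the slab. So the stored subsets of the slab with more than $c$ points have total size $\Omega(N^{e+\eps})$. Averaging over $f$ and using \eqref{e:vol}, we see that at least $N^{e+\Psi-O(\eps)}$ subsets are stored.

On a pointer machine, a query explores a tree of bounded degree, a constant fraction of whose nodes hold distinct reported points. It contains $\Omega(N^{e+\eps})$ disjoint subtrees of constant size with more than $c$ reported points each. A structure of size $S$ has $O(S)$ subtrees of constant size, and the same averaging applies.
\end{proof}

\section{Remark: On the remaining cases}\label{s:remark}

We conjecture that $\sigma_d(q)$ is the optimal exponent for all $d$ and all $0<q<1-1/d$. The key lemma has the conjectured cost in every dimension and for every order. There are two losses, both in Section~\ref{s:main}.

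First, a block with $e(J)<d-1$ pays for the leaves used by the other blocks, but does not profit from them. It compensates by using the higher order $k_e$. For $d=3$ this is free exactly when $\binom{k+2}2\le\binom{k+2}3$, which is the source of the restriction $q\le2/5$.

Second, for $2\le e\le d-2$, the trees in $\R^e$ have a larger degree than those in $\R^{d-1}$. So Lemma~\ref{l:trees}(iii) does not bound their common refinement, and we pay for them separately. This causes the factor $1+o(1)$ for $d\ge4$.

\begin{thebibliography}{99}
\small
\bibitem{AC1} P. Afshani and P. Cheng. Lower bounds for semialgebraic range searching and stabbing problems. arXiv:2012.00704.
\bibitem{AC2} P. Afshani and P. Cheng. On semialgebraic range reporting. In \emph{Proc. 38th Symp. Comput. Geom.}, 2022. arXiv:2203.07096.
\bibitem{AAEKS} P. K. Agarwal, B. Aronov, E. Ezra, M. J. Katz, and M. Sharir. Intersection queries for flat semi-algebraic objects in three dimensions and related problems. arXiv:2203.10241.
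\bibitem{AAEZ} P. K. Agarwal, B. Aronov, E. Ezra, and J. Zahl. An efficient algorithm for generalized polynomial partitioning and its applications. \emph{SIAM J. Comput.} 50, 2021.
\bibitem{AES} P. K. Agarwal, E. Ezra, and M. Sharir. Semi-algebraic off-line range searching and biclique partitions in the plane. In \emph{Proc. 40th Symp. Comput. Geom.}, 2024.
\bibitem{AMS} P. K. Agarwal, J. Matou\v{s}ek, and M. Sharir. On range searching with semialgebraic sets II. \emph{SIAM J. Comput.} 42, 2013.
\bibitem{BPR} S. Basu, R. Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
\bibitem{BB} M. Bays and E. Breuillard. Projective geometries arising from Elekes--Szab\'o problems. arXiv:1806.03422.
\bibitem{BP} E. Bombieri and J. Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.} 59, 1989.
\bibitem{CCZ} T. M. Chan, P. Cheng, and D. W. Zheng. Semialgebraic range stabbing, ray shooting, and intersection counting in the plane. arXiv:2403.12303.
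\bibitem{Cha89} B. Chazelle. Lower bounds on the complexity of polytope range searching. \emph{J. Amer. Math. Soc.} 2, 1989.
\bibitem{Cha93} B. Chazelle. Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.} 9, 1993.
\bibitem{CR} B. Chazelle and B. Rosenberg. Simplex range reporting on a pointer machine. \emph{Comput. Geom.} 5, 1996.
\bibitem{EP} A. J. Engler and A. Prestel. \emph{Valued Fields}. Springer, 2005.
\bibitem{Guth} L. Guth. Polynomial partitioning for a set of varieties. \emph{Math. Proc. Cambridge Philos. Soc.} 159, 2015.
\bibitem{GK} L. Guth and N. H. Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.} 181, 2015.
\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175, 2012.
\bibitem{Hru} E. Hrushovski. On pseudo-finite dimensions. \emph{Notre Dame J. Formal Logic} 54, 2013.
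\bibitem{Kau} R. Kaufman. On Hausdorff dimension of projections. \emph{Mathematika} 15, 1968.
\bibitem{MP} J. Matou\v{s}ek and Z. Pat\'akov\'a. Multilevel polynomial partitions and simplified range searching. \emph{Discrete Comput. Geom.} 54, 2015. arXiv:1406.3058.
\bibitem{Ptak} V. Pt\'ak. A combinatorial theorem on systems of inequalities and its application to analysis. \emph{Czechoslovak Math. J.} 9, 1959.
\bibitem{SZ} M. Sharir and J. Zahl. Cutting algebraic curves into pseudo-segments and applications. arXiv:1604.07877.
\bibitem{TY} J. Tidor and H.-H. H. Yu. Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity, Tur\'an, and Zarankiewicz results. arXiv:2407.20221.
\end{thebibliography}
\end{document}
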